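# Almost Kähler metrics of negative Ricci curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every closed symplectic manifold of dimension at least 10 carries a compatible metric of negative Ricci curvature. In every dimension at least 4 there is a compatible metric whose Ricci tensor has negative definite $J$-invariant part. In dimension 4, the space of compatible metrics of negative scalar curvature is contractible.

## 1. Introduction

A metric $g$ on a symplectic manifold $(M,\omega)$ is *compatible*, or *almost Kähler*, if $g=\omega(\cdot,J\cdot)$ for an almost complex structure $J$. For a symmetric tensor $S$, put $S^+=\frac12(S+S(J\cdot,J\cdot))$. The trace of $\mathrm{Ric}^+$ is the scalar curvature, so
$$\mathrm{Ric}<0\ \Longrightarrow\ \mathrm{Ric}^+<0\ \Longrightarrow\ \mathrm{scal}<0 .$$

**Previous results.** Lohkamp [Lo] proved that every manifold of dimension at least 3 has a metric with $\mathrm{Ric}<0$. Kim [K1] proved that every closed symplectic 4-manifold has a compatible metric with $\mathrm{scal}<0$, and extended this to all dimensions $\ge4$ in [K2]. Kim and Sung [KS] realized every function that is somewhere negative and somewhere zero as an almost Kähler scalar curvature, allowing $\omega$ to change by scaling and diffeomorphism. LeBrun [Le] showed that in dimension 4 the compatible metrics with negative Yamabe constant are $C^0$-dense.

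As far as I know, all previous results on negative curvature for arbitrary symplectic manifolds concern scalar curvature only. In dimension 4, Kim [K1, Remark 4] asked whether one can achieve $\mathrm{Ric}<0$, and whether the space of compatible metrics with $\mathrm{scal}<0$ is contractible.

**New results.** Let $(M^{2n},\omega)$ be any closed symplectic manifold.

**Theorem A.** *If $2n\ge10$, there is an $\omega$-compatible metric with $\mathrm{Ric}<0$.*

**Theorem B.** *If $2n\ge4$, there is an $\omega$-compatible metric with $\mathrm{Ric}^+<0$.*

**Theorem C.** *If $2n=4$, the compatible metrics with $\mathrm{Ric}^+<0$ are $C^0$-dense among all compatible metrics. They form a contractible space in the $C^\infty$ topology, as do the compatible metrics with $\mathrm{scal}<0$.*

Theorem B strengthens the existence theorems of [K1, K2] for closed manifolds in every dimension. Theorem C answers Kim's second question. Theorem A answers the analogue of his first question in dimensions $\ge10$. I do not settle the existence of compatible metrics with $\mathrm{Ric}<0$ in dimensions 4, 6 and 8.

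**Method.** We first treat tori. On a general $M$, we then construct a metric that, away from a Kähler core, is negatively curved along a field of complex lines except on disjoint thin walls. Oscillations spread this negativity to the other directions, and the torus metric is used to repair the walls.

The use of oscillations with correctors goes back to Nash. Their quadratic effect on Ricci curvature is familiar from high-frequency gravitational waves, and [ART] uses a similar device for Riemannian scalar curvature. Coloured coverings are used as in [Lo].

## 2. Curvature formulas

Products of 1-forms are symmetrized, and $\Delta=\operatorname{tr}\nabla^2$. The letters $c,C$ denote positive constants.

Call a symmetric tensor $h$ *anti-invariant* if $h^+=0$. Then $g'=ge^h$ is again compatible, with $J'=Je^h$, and every compatible metric has this form for a unique $h$. For $X\neq0$, the map $h\mapsto h(X,\cdot)$ from anti-invariant tensors to covectors is onto. Polar decomposition turns any metric into a compatible one. It is smooth and pointwise, and it fixes compatible metrics.

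Since $g$ and $g'$ have the same volume form,
$$\mathrm{Ric}(g')_{ij}-\mathrm{Ric}(g)_{ij}=\nabla_k\Gamma^k_{ij}-\Gamma^k_{il}\Gamma^l_{jk},\qquad \Gamma^k_{ij}=\tfrac12g'^{kl}(\nabla_ig'_{jl}+\nabla_jg'_{il}-\nabla_lg'_{ij}).\tag{1}$$
The linearization is
$$\mathcal Lh=-\tfrac12\Delta h+\operatorname{sym}\nabla\operatorname{div}h+\mathrm{Rm}*h.\tag{2}$$

Now consider a block metric $\gamma_{ij}(z,y)dz_idz_j+G_{ab}(z,y)dy_ady_b$ in which both determinants are constant. Formula (1), applied with the flat coordinate connection, gives
$$\begin{aligned}
\mathrm{Ric}_{ab}&=\mathrm{Ric}(G)_{ab}-\tfrac12\big(G\,\partial_i(\gamma^{ij}G^{-1}\partial_jG)\big)_{ab}-\tfrac14\langle\partial_a\gamma,\partial_b\gamma\rangle,\\
\mathrm{Ric}_{ia}&=\tfrac12(\operatorname{div}_\gamma\partial_a\gamma)_i+\tfrac12(\operatorname{div}_G\partial_iG)_a-\tfrac12(\gamma^{-1}\partial_b\gamma)^j_i\,(G^{-1}\partial_jG)^b_a .
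\end{aligned}\tag{3}$$
The formula for $\mathrm{Ric}_{ij}$ follows by exchanging the two blocks.

## 3. Dimension four: proof of Theorem C

Let $\varphi$ be a coordinate function on a ball, and put $\xi=d\varphi$. Let $\Sigma$ be the complex line bundle orthogonal to $\nabla\varphi$, and let $\sigma$ be a unit $(1,0)$-form on $\Sigma$. For a compactly supported function $a$, put $u(\vartheta)=\operatorname{Re}(e^{i\vartheta}a\sigma^2)$. Dots denote $\vartheta$-derivatives, so $|\dot u|^2=a^2/2$.

Take $h=\lambda^{-1}u(\lambda\varphi)+\lambda^{-2}k(\lambda\varphi)$, with $k(\vartheta)$ anti-invariant and periodic, and put $g'=ge^h$. Then
$$\mathrm{Ric}(g')=\mathrm{Ric}(g)+\tfrac\lambda2|\xi|^2g'(u\cdot,\cdot)-\tfrac18a^2\xi^2+S-\tfrac12|\xi|^2\ddot k+\xi\cdot\ddot k(\nabla\varphi,\cdot)+O(\lambda^{-1}),$$
where $S=-\nabla_{\nabla\varphi}\dot u-\frac12(\Delta\varphi)\dot u+\xi\cdot\operatorname{div}\dot u$. The linear terms come from (2). The quadratic terms of order one involve no derivatives of the coefficients, so they can be read off from (3) for a plane wave in flat space.

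The endomorphism $u$ anticommutes with $J'$ up to $O(\lambda^{-2})$. Hence the term of order $\lambda$ contributes only $O(\lambda^{-1})$ to $\mathrm{Ric}^+(g')$.

The trace of $S$ over $\Sigma$ is zero, so $S^+$ vanishes on $\Sigma$. Therefore $S^+=(\xi\beta)^+$ for a 1-form $\beta$ depending linearly on $S$. Choose $k$ linearly in $\beta$ with $k(\nabla\varphi,\cdot)=\beta$. Then $\ddot k=-k$, and
$$\mathrm{Ric}^+(g')=\mathrm{Ric}^+(g)-\tfrac18a^2(\xi^2)^++O(\lambda^{-1}),\qquad g'=g+O(\lambda^{-1}).\tag{4}$$

Choose finitely many pairs $(a_j,\varphi_j)$ with $\sum a_j^2d\varphi_j^2\ge Cg$, where $C$ is large. Applying (4) successively proves density.

For contractibility, let $\mathcal N$ be either space in Theorem C. A smooth family in $\mathcal N$ parametrized by a sphere extends to a family of compatible metrics parametrized by a ball. Apply (4) with parameters, multiplying the $a_j$ by a cutoff on this ball. Take the cutoff to vanish near the sphere and to equal 1 wherever the family leaves $\mathcal N$. For large $C$ and successively large frequencies, the new family lies in $\mathcal N$. Thus $\mathcal N$ is weakly contractible. It is an open subset of a Fréchet space, so it is contractible [P]. ∎

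## 4. Tori

**Proposition 1.** *For $m\ge4$, standard symplectic $\mathbb R^{2m}$ has a compatible metric with $\mathrm{Ric}<0$ that is periodic under a lattice.*

### The background metric

By uniformization there is a conformal immersion $U:\mathbb C/\Gamma\to\mathbb R^3$ of some flat torus. On $E=\mathbb C/R\Gamma$, put $u(z)=R\,U(z/R)$.

Let $y_a$ be symplectic coordinates on $H=\mathbb R^{2m-2}$, with conjugate pairs $(a,\bar a)$. Put $w_a=-w_{\bar a}=u_j$ for the $j$-th pair, $j\le3$, and $w_a=0$ for the other pairs. The metric
$$g=|dz|^2+\sum_a(e^a)^2,\qquad e^a=e^{w_a}dy_a,$$
is compatible. Write $s_a=\nabla w_a$. Conformality gives
$$\sum_a dw_a^2=\kappa|dz|^2,\qquad |s_a|^2\le\kappa/2,$$
where $\kappa$ lies between positive constants independent of $R$.

We shall fix large constants $L,Q,\lambda$, in this order, and then let $R\to\infty$. Over discs of fixed radius, after constant rescalings of the $y_a$, the metric approaches a *frozen model* in which the slopes $s_a$ are constant. By (3), that model has $\mathrm{Ric}=-\kappa|dz|^2$. Our perturbation will have derivatives bounded independently of $R$. It therefore suffices to obtain a negative upper bound for its Ricci tensor in the frozen models, uniformly in the slopes.

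### A corrector

Let $X\in E^*\cdot H^*$ be a complexified anti-invariant tensor with constant coefficients in the coframe $(dz_i,e^b)$. Let $\varphi$ be a positive multiple of $y_a$, so that $|d\varphi|$ is proportional to $e^{-s_a\cdot z}$. For $\nu\in\mathbb R^2$, put
$$k=|d\varphi|^{-1}e^{i(\nu\cdot z+\varphi)}X.$$
Using (2) and $\nabla dz_i=\sum_b(s_b)_i(e^b)^2$, we get
$$(\mathcal Lk)_{HH}=ie^{i(\nu\cdot z+\varphi)}\Big[e^a\cdot\big(X(i\nu-s_a,\cdot)+\operatorname{div}X\big)+\sum_bX(e_a,s_b)(e^b)^2\Big]+O(|d\varphi|^{-1}).$$

The last sum is a diagonal anti-invariant tensor $Y=\sum Y_b(e^b)^2$. The leading term of $\mathcal L(-2|d\varphi|^{-2}e^{i\varphi}Y)$ is $e^{i\varphi}(-Y+2Y_a(e^a)^2)$. After adding a term of this kind to $k$, we therefore have
$$(\mathcal Lk)_{HH}=ie^{i(\nu\cdot z+\varphi)}\,e^a\cdot D_a(\nu)X+O(|d\varphi|^{-1}),\qquad D_a(\nu)X=iX(\nu,\cdot)+B_aX.\tag{5}$$
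Here $B_a$ is a bounded linear map independent of $\nu$.

For $\nu\ne0$, the map $X\mapsto X(\nu,\cdot)$ is an isomorphism onto $H^*\otimes\mathbb C$. Hence $\det D_a(\nu)$ is a polynomial with bounded coefficients and a fixed nonzero leading part.

Multiplying $k$ by a cutoff at scale $L$ adds an error $O(1/L)$ to (5). Replacing the phase $\varphi$ by $\varphi\pm\varphi'$, with $\varphi'$ linear in $y$ and $|d\varphi'|\ll|d\varphi|$, adds an error $O(|d\varphi'|/|d\varphi|)$.

### The waves

Cover $E$ by discs of radius $L$ with $L$-separated centres $p$. Take cutoffs $\chi_p$ at scale $L$, equal to 1 on these discs and supported in the doubled discs. There is one wave for each pair $l=(p,a)$.

Colour the waves with a bounded number of colours $j=1,2,\dots$, so that overlapping waves have different colours. For a wave of colour $j$, put
$$\lambda_l=Q^j\lambda,\qquad \varphi_l=\lambda_le^{w_a(p)}y_a.$$
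At the end we perturb these finitely many frequencies slightly to rational numbers, which makes the metric periodic in $y$.

By induction on the colour, choose $\nu_l$ with $|\nu_l|^2\le\min\kappa/10$ such that
$$|\nu_l|,\quad|\det D_a(2\nu_l)|,\quad|\det D_a(\nu_l\pm\nu_{l'})|\ \ge c_0\tag{6}$$
for all overlapping waves $l'$ of lower colour. Here the slopes are evaluated at $p$. Such a choice exists with $c_0>0$ independent of $L,Q,\lambda,R$. Indeed, the product of $|\nu|^2$ and the boundedly many determinants ranges over a compact set of nonzero polynomials in $\nu$, and each factor is bounded above on the disc.

For the wave $l=(p,a)$, use orthonormal coordinates centred at $p$ in which $s_a=(\beta,0)$. Put $\sigma=s_a+i\nu_l\in\mathbb C^2$ and
$$f=\frac{\chi_p\operatorname{Re}e^{\sigma\cdot z+i\varphi_l}}{\lambda^2\lambda_l|\sigma|},\qquad h_l=\begin{pmatrix}-\partial_2f&\partial_1f\\ \partial_1f&\partial_2f\end{pmatrix}.$$
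Then $\operatorname{div}_Eh_l=(0,\Delta_Ef)$.

Replace $|dz|^2$ by $|dz|^2e^h$, where $h=\sum h_l=O(\lambda^{-3})$. By (3), the linear change in $\mathrm{Ric}_{HH}$ is
$$\sum_{l,b}(\operatorname{div}_Eh_l)(s_b)\,(e^b)^2.$$
For the wave $(p,a)$, the coefficients with $b=a,\bar a$ vanish. Consequently, again by (3), the replacement
$$w_b\longmapsto w_b-\sum_l|d\varphi_l|^{-2}(\operatorname{div}_Eh_l)(s_b)$$
cancels this linear change up to $O(\lambda^{-5})$. It also preserves compatibility.

Put $\Theta_l=\nu_l\cdot z+\varphi_l$. Formula (3) now gives
$$\begin{aligned}
\mathrm{Ric}_{EE}&=-\kappa|dz|^2+O(\lambda^{-1}),\\
\lambda^2\,\mathrm{Ric}_{EH}&=\sum_l\chi_p\operatorname{Re}(ie^{i\Theta_l}v_l)\otimes e^a+O(1/L)+O(\lambda^{-1}),\\
\lambda^4\,\mathrm{Ric}_{HH}&=-\tfrac14\Big|\sum_l\chi_p\operatorname{Re}(ie^{i\Theta_l}P_l)\,e^a\Big|^2+O(1/L)+O(\lambda^{-1}),
\end{aligned}$$
where
$$P_l=\frac1{|\sigma|}\begin{pmatrix}-\sigma_2&\sigma_1\\ \sigma_1&\sigma_2\end{pmatrix},\qquad v_l=\frac{(\beta\sigma_2,\ \frac12\sigma\cdot\sigma-\beta\sigma_1)}{|\sigma|}=\Big(\frac{\beta\sigma_2}{|\sigma|},-\frac{|\sigma|}2\Big).$$
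The constants in $O(1/L)$ are independent of $L,Q,\lambda$, because the factor $e^{s_a\cdot z}$ in $f$ cancels the variation of $|d\varphi_l|$. The constants in $O(\lambda^{-1})$ may depend on $L$ and $Q$. We have
$$|P_l|^2=2,\qquad |v_l|^2\le\beta^2/4+\tfrac54|\nu_l|^2\le\kappa/4.$$

### Negativity

Since $\mathrm{Ric}_{EE}<0$, it suffices to make the Schur complement negative. Up to $O(\lambda^{-1})$, this complement multiplied by $\lambda^4$ is
$$\mathcal S=\lambda^4\big(\mathrm{Ric}_{HH}+\kappa^{-1}\mathrm{Ric}_{HE}\mathrm{Ric}_{EH}\big).$$
The non-oscillating part of $\mathcal S$ is
$$\sum_l\tfrac12\chi_p^2\big(-\tfrac14|P_l|^2+|v_l|^2/\kappa\big)(e^a)^2\le-\tfrac18\sum_a(e^a)^2.$$

The remaining main terms have the form
$$\chi_p\chi_{p'}\operatorname{Re}\big(C_{ll'}e^{i(\Theta_l\pm\Theta_{l'})}\big)e^ae^{a'},$$
with bounded constants $C_{ll'}$. Here either $l'$ has lower colour than $l$, or $l'=l$ and the sign is $+$.

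By (5) and (6), each such term is cancelled by a further anti-invariant perturbation $\lambda^{-4}\chi_p\chi_{p'}\operatorname{Re}k$, with $X$ bounded. These perturbations have size $O(\lambda^{-5})$, so they change the other blocks of the Ricci tensor by only $O(\lambda^{-3})$. We obtain
$$\mathcal S\le\Big(-\frac18+\frac CL+\frac{Ce^{CL}}Q+\frac{C(L,Q)}\lambda\Big)\sum_a(e^a)^2.$$
Choosing $L,Q,\lambda,R$ successively large proves Proposition 1. ∎

## 5. Two perturbation lemmas

The first lemma lowers the Ricci curvature along a surface factor.

**Lemma 2.** *Let $G$ be a periodic compatible metric on $\mathbb R^{2m}$, $m\ge2$, and let $\eta>0$. There are $c,\kappa_0>0$ and a smooth family of compatible metrics $G^v$, $v\in\mathbb C^3$, with $G^0=G$ and the following property. Let $(\Sigma,\gamma)$ be a surface with Gauss curvature $K$, and let $v:\Sigma\to\mathbb C^3$ satisfy $|v|+|dv|+|\Delta v|\le\kappa_0$. Then, as quadratic forms,*
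$$\mathrm{Ric}(\gamma+G^v)\le K\gamma-c\,|dv(\cdot)|^2+\mathrm{Ric}(G^v)+\eta G^v.$$
*The family has uniformly bounded derivatives of each order for $|v|\le\kappa_0$.*

*Proof.* Let $\varphi_1,\varphi_2$ be Poisson-commuting linear coordinates, and put $\varphi_3=\varphi_1+\varphi_2$. The forms $\theta_i=(d\varphi_i)^{1,0}$, $i=1,2$, are pointwise independent. The three forms
$$\sigma_j=\theta_1(\nabla\varphi_j)\theta_2-\theta_2(\nabla\varphi_j)\theta_1$$
are pairwise independent, so their squares are linearly independent. Also $\sigma_j(\nabla\varphi_j)=0$.

Choose periodic complexified anti-invariant tensors $P_j$ with $iP_j(\nabla\varphi_j,\cdot)=-\operatorname{div}\sigma_j^2$. Then $h_j=e^{i\lambda\varphi_j}(\sigma_j^2+\lambda^{-1}P_j)$ has divergence $O(1/\lambda)$. Put
$$G^v=G\exp\sum_j\operatorname{Re}(v_jh_j).$$

Fix $\lambda$ large. For sufficiently small $v$, the derivative $\dot G$ in a direction $\dot v$ satisfies $|\dot G|\ge c|\dot v|$ and $|\operatorname{div}\dot G|\le C|\dot v|/\lambda$, with $c,C$ independent of $\lambda$. By (3), the three blocks of the Ricci tensor are
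$$K\gamma_{ij}-\tfrac14\langle\partial_iG^v,\partial_jG^v\rangle,\qquad \tfrac12\operatorname{div}\partial_iG^v,\qquad \mathrm{Ric}(G^v)+O_\lambda(|dv|^2+|\Delta v|).$$
The Cauchy–Schwarz inequality gives the result. ∎

The second lemma uses a hyperbolic surface factor to lower the Ricci curvature in all other directions.

Consider an almost Kähler manifold of dimension $2m+2$ with an orthogonal splitting $\Sigma\oplus H$ of its tangent bundle, where $\Sigma$ is a complex line bundle. Let $\pi$ be the projection to $\Sigma$, and put $g_\Sigma=g(\pi\cdot,\pi\cdot)$. Let $\mu$ and $\alpha$ be positive functions, called the *scale* and the *weight*. Put
$$\delta=\mu|\nabla\pi|+\mu^2|\nabla^2\pi|.$$

Suppose we are given finitely many open *patches* $U$, in $N_0$ colours, with patches of the same colour disjoint. Each patch is identified with an open subset of $\mathbb H\times\mathbb R^{2m}$, with coordinates $(z,y)$, where $\mathbb H$ is the hyperbolic upper half-plane. Assume the following for a constant $C_0$ and an integer $B\ge0$.

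1. For a constant $\mu_U$, the data $(\mu_U^{-2}g,J,\pi)$ are $\delta_0$-close in $C^{10}$ to those of a product $\mathbb H\times(\mathbb R^{2m},G_U)$, and $|\mu/\mu_U-1|\le\delta_0$. The metric $G_U$ is compatible, and its matrix and inverse matrix have $C^{12}$ norm at most $C_0$.
2. On $U$, we have $\alpha=\min\{1,(c_U/\operatorname{Im}z)^B\}$ for some $c_U\in(0,\infty]$.
3. There are cutoffs $\chi_U,\tilde\chi_U\in C_c^\infty(U)$ with $\tilde\chi_U=1$ on $\operatorname{supp}\chi_U$. In the product metric, their $C^{10}$ norms are at most $C_0$ and their gradients are at most $\eta$.

**Lemma 3.** *There are $\eta,t_0,c,C>0$, depending only on $m,N_0,C_0,B$, with the following property. If $\delta_0\le t_0$ and $0<t\le t_0$, there is a compatible metric $g'$, equal to $g$ outside the patches, such that*
$$|g'-g|+\mu^2|\mathrm{Ric}(g')-\mathrm{Ric}(g)|\le Ct\alpha.\tag{7}$$
*Wherever some $\chi_U$ equals 1, it also satisfies*
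$$\mu^2\big(\mathrm{Ric}(g')-\mathrm{Ric}(g)\big)\le\tfrac14g_\Sigma+(C\delta^2-ct^2\alpha^2)g.\tag{8}$$
*Both estimates also hold for $\mathrm{Ric}^+$.*

*Proof.* The estimates are scale invariant, so we take $\mu_U=1$ when working in $U$. We need two facts about $\mathbb H$. For them, regard $\alpha$ as a function of $\operatorname{Im}z$.

*(a) There are boundedly many holomorphic quadratic differentials $q_i$ with $c\alpha^2\le\sum|q_i|^2\le C\alpha^2$.*

We use lacunary series, as Ramey and Ullrich did for Bloch functions. Put
$$q_i=\sum_{j\in\mathbb Z,\ j\equiv i\ (\mathrm{mod}\ N_1)}4^j\alpha(2^{-j})\exp(\sqrt{-1}\,2^jz)\,dz^2.$$
Write $x=2^j\operatorname{Im}z$. Up to a fixed factor, the norm of the $j$-th term divided by $\alpha$ is at most $x^2\max(1,x^B)e^{-x}$. It is at least $e^{-1}$ when $1\le x<2$. For $N_1=N_1(B)$ large, this term dominates the rest of its residue class, which proves (a). Cauchy's estimates bound the derivatives of $q_i$ by multiples of $\alpha$.

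*(b) Let $S$ be a compactly supported $H^*$-valued function on the product with $|S|\le\alpha^2$. Then there is an anti-invariant tensor $X\in\Sigma^*\cdot H^*$ with $\operatorname{div}_{\mathbb H}X=S$ and $|X|\le C\alpha^2$.*

Write $X=2\operatorname{Re}(dz\cdot\psi)$, with $\psi$ of type $(1,0)$ on $H$. It suffices to solve $\partial_{\bar z}\psi=F$, where $F$ is the $(1,0)$-form with $2(\operatorname{Im}z)^2\operatorname{Re}F=S$. Use the weighted Cauchy formula
$$\psi(z)=\frac1\pi\int_{\mathbb H}\frac{F(\zeta)}{z-\zeta}\Big(\frac{\zeta-\bar\zeta}{z-\bar\zeta}\Big)^{2B+2}dA(\zeta).$$
We have $\alpha(\zeta)\le\alpha(z)\max\{1,(\operatorname{Im}z/\operatorname{Im}\zeta)^B\}$. The integrand is therefore bounded by $C\alpha(z)^2|z-\zeta|^{-1}|z-\bar\zeta|^{-2}$. This gives $|\psi|\le C\alpha^2/\operatorname{Im}z$, as required. Weighted bounds on derivatives of $S$ give corresponding bounds for $X$, by differentiation in $y$ and interior estimates in $z$.

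*Expansion of the Ricci tensor.* Let $h$ be a trace-free symmetric tensor on $\Sigma$, and let $k\in\Sigma^*\cdot H^*$ be anti-invariant. Suppose that, with two derivatives, they are $O(\alpha)$ and $O(\alpha^2)$ respectively. Put $g'=ge^{th+t^2k}$ and $D=\mathrm{Ric}(g')-\mathrm{Ric}(g)$.

Any component of $\nabla h$ or $\nabla^2h$ with one of the two slots of $h$ in $H$ is $O(\delta\alpha)$. So for $a,b$ in $H$ and $i,j$ in $\Sigma$, formula (1) gives
$$\begin{aligned}
D_{ij}&=O(t\alpha),\\
D_{ia}&=\tfrac t2\nabla_a(\operatorname{div}h)_i+t\,\mathrm{Rm}*h+O(t\alpha\delta+t^2\alpha^2),\\
D_{ab}&=t^2\big[-\tfrac14\langle\nabla_ah,\nabla_bh\rangle+(\operatorname{sym}\nabla\operatorname{div}k)_{ab}+\mathrm{Rm}*k\big]+O(t\alpha\delta+t^3\alpha^3).
\end{aligned}\tag{9}$$

*Choice of $h$ and $k$.* Use one wave for each triple $l=(U,i,a)$. Its *type* consists of the colour of $U$ and the indices $i,a$. Order the boundedly many types, and let the frequency $\lambda_l$ depend only on the type. Put
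$$h_l=\lambda_l^{-1}\chi_U\operatorname{Re}(e^{i\lambda_ly_a}q_i),\qquad u_l=\chi_U\operatorname{Re}(ie^{i\lambda_ly_a}q_i),\qquad \xi_l=dy_a|_H.$$
Define
$$S_l=\chi_U\sum_{l'<l}\langle u_{l'},iq_i\rangle\,\xi_{l'},$$
where the sum runs over waves of earlier type and the pairing is complex bilinear. Apply (b) to the real and imaginary parts of $S_l$ to obtain $X_l$, and put
$$k_l=(2\lambda_l)^{-1}\tilde\chi_U\operatorname{Re}(-ie^{i\lambda_ly_a}X_l).$$
We have $|X_l|\le C\alpha^2$ independently of all frequencies. The bounds for its derivatives depend only on earlier frequencies.

Let $h=\sum h_l$ and $k=\sum k_l$, regarded as endomorphisms. Throughout, we pass between the model bundles and the actual bundles by orthogonal projection.

Choose the frequencies successively large, and then $\delta_0$ small. Up to arbitrarily small multiples of $\alpha^2$, we have on $H$
$$\langle\nabla_\cdot h,\nabla_\cdot h\rangle=\sum|u_l|^2\xi_l^2+2\sum\xi_l\operatorname{Re}(e^{i\lambda_ly_a}S_l),$$
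$$\operatorname{sym}\nabla\operatorname{div}k=\tfrac12\sum\xi_l\operatorname{Re}(e^{i\lambda_ly_a}S_l)+O(\eta\alpha^2).$$
Holomorphic quadratic differentials are divergence free, so we also get $|\nabla_H\operatorname{div}h|\le C\eta\alpha$. The constants multiplying $\eta$ are independent of the frequencies. The curvature terms in (9) are negligible, since $|h|/\alpha$ and $|k|/\alpha^2$ are arbitrarily small.

The cross terms thus cancel in (9). Where some $\chi_U=1$, fact (a) gives, for small $\eta$ and then small $t_0$,
$$D_{HH}\le(-ct^2\alpha^2+Ct\alpha\delta)g,\qquad |D_{\Sigma H}|\le C_1\eta t\alpha,$$
with $c,C_1$ independent of $\eta$. Cauchy–Schwarz now gives (8), with $\frac18$ in place of $\frac14$. Estimate (7) is immediate.

For $\mathrm{Ric}^+$, write $J'v=Jv+e$. Then
$$e_\Sigma=O(t\alpha|v_\Sigma|+t^2\alpha^2|v|),\qquad e_H=O(t^2\alpha^2|v_\Sigma|+t^3\alpha^3|v|).$$
The tensor $\mathrm{Ric}(g)$ is bounded, and its mixed block is $O(\delta)$. Apply the estimate for $D$ to $v$ and to $J'v$. Replacing $J'v$ by $Jv$ costs at most $Ct|v_\Sigma|^2+C(t^3\alpha^2+\delta^2)|v|^2$, which is absorbed in (8). ∎

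## 6. From tori to all symplectic manifolds

**Proposition 4.** *Let $m\ge2$. Suppose $\mathbb R^{2m}$ has a periodic compatible metric $G_1$ with $\mathrm{Ric}<0$. Then every closed symplectic manifold of dimension $2m+2$ has a compatible metric with $\mathrm{Ric}<0$. The same statement holds for $\mathrm{Ric}^+$.*

**Deduction of Theorems A and B.** Theorem A follows from Propositions 1 and 4, and it gives Theorem B in dimensions $\ge10$. Theorem C gives Theorem B in dimension 4, and in particular a periodic metric with $\mathrm{Ric}^+<0$ on $\mathbb R^4$.

Apply Lemma 2 to that metric, taking $\lambda$ so that the $e^{i\lambda\varphi_j}$ are periodic. Use the flat plane and $v=\kappa(e^{ix_1},e^{ix_2},0)$ with $\kappa$ small. This gives a periodic metric with $\mathrm{Ric}^+<0$ on $\mathbb R^6$. Proposition 4 then covers dimensions 6 and 8. ∎

We prove Proposition 4 for $\mathrm{Ric}$. The same proof applies to $\mathrm{Ric}^+$, using the $J$-invariant part of the inequality in Lemma 2 and the last assertion of Lemma 3. Assume that $M$ is connected, and put $n=m+1$.

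### Step 1. A core and a vector field

By Darboux's theorem, there is a compatible structure $(g_0,J_0)$ that is complex hyperbolic on a small ball. Inside this ball choose a nonempty compact strictly pseudoconvex domain $W$, possibly disconnected, with $\chi(W)=\chi(M)$ and connected complement.

For this we take a disjoint union of small balls and thin tubes around genus-two surfaces in $\mathbb R^3\subset\mathbb C^n$. These have Euler characteristics $1$ and $-2$. The tubes are strictly pseudoconvex because the squared distance to a totally real submanifold is strictly plurisubharmonic near it.

Let $\varrho$ be the signed distance to $Y=\partial W$, positive outside $W$. Since $\chi(M\setminus\operatorname{int}W)=0$, Hopf's theorem extends $\nabla\varrho$ to a unit vector field $Z$ on a neighbourhood of $M\setminus\operatorname{int}W$.

Let $\varepsilon$ be small, put $\Lambda=|\log\varepsilon|$, and let $A\ge\Lambda$. Define
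$$\Omega_0=\varepsilon^{-2}\omega,\quad \vartheta_1=\frac{Z^\flat}{\varepsilon A},\quad\vartheta_2=\frac{A(J_0Z)^\flat}{\varepsilon},\quad g_H=\varepsilon^{-2}g_0|_{\langle Z,J_0Z\rangle^\perp}.$$
The metric $\bar g=\vartheta_1^2+\vartheta_2^2+g_H$ is $\Omega_0$-compatible.

We write $O^*(\varepsilon)$ for a quantity bounded, with 20 derivatives, by $C\varepsilon A^N$. The exponents that occur below depend only on $n$. Fix $N$ larger than all of them and set
$$A=\varepsilon^{-1/(4N)}.$$
Thus $O^*(\varepsilon)$ is $O(\varepsilon^{3/4})$. We write $o(1)$ for a quantity tending to zero in $C^{12}(\bar g)$ as $\varepsilon\to0$, with all other constants fixed.

Affine rescalings of a fixed finite atlas give *adapted coordinates* $(r,\theta,y)\in\mathbb R\times\mathbb R\times\mathbb R^{2m}$ on balls of radius $100\Lambda$. In them, up to $O^*(\varepsilon)$,
$$\vartheta_1=dr,\qquad\vartheta_2=d\theta,\qquad g_H=|dy|^2,$$
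and $\Omega_0$ is standard. Up to $O^*(\varepsilon)$, the transition maps are translations composed with unitary maps of $y$.

We shall cover sets by congruent boxes $\{|r|<L_1,\ |(\theta,y)|<L_2\}$ in these coordinates. We always choose a maximal separated set of centres. By volume counting, each twentyfold enlarged box then meets a number of other enlarged boxes bounded in terms of $n$ alone.

### Step 2. A Kähler collar

Choose a smooth function $w$ on $(-\infty,0)$ such that:

- $w=0$ for $s\le-2$, and $w=-\log|s|$ for $s\ge-\frac12$;
- $w''>0$ for $s>-2$, and $w''$ is nondecreasing near $-2$.

Then $0\le w'\le Cw''$. Let $\Phi''=e^{2w}-1$, with $\Phi=0$ for $s\le-2$.

Put $s=\varrho/\varepsilon$ and $d^cs=-ds\circ J_0$. On the part of $W$ where $s\le-1/(2A)$, consider the Kähler form
$$\Omega_K=\Omega_0+dd^c\Phi(s)=\Omega_0+\Phi''ds\wedge d^cs+\Phi'dd^cs.$$
In the metric $\varepsilon^{-2}g_0$ we have $|dd^cs|=O(\varepsilon)$. Strict pseudoconvexity gives
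$$dd^cs\ge c\varepsilon\Omega_0-C\varepsilon\,ds\wedge d^cs.$$

Expanding the determinant gives
$$\Omega_K^n/\Omega_0^n=e^{2w+\psi},\qquad \psi=\varepsilon\Phi'\,F(p,\varepsilon\Phi',e^{-2w}),$$
where $p\in M$ and $F$ is a smooth function independent of $\varepsilon$. The functions $\Phi',\Phi'',\Phi'''$ are bounded by $Ce^{2w}w'$. Hence
$$dd^c\psi=O(\varepsilon A^Nw'')\,ds\wedge d^cs+O(\varepsilon^2A^Nw').$$
The Ricci form therefore decreases by
$$dd^c(w+\psi/2)\ge\tfrac34w''ds\wedge d^cs+c\varepsilon w'\Omega_0.\tag{10}$$
In particular, the Kähler metric $g_K$ has negative Ricci curvature.

Push $(g_K,\Omega_K)$ forward along the normal geodesics of $Y$ by the map $s\mapsto s+\Phi'(s)$. This map is the identity for $s\le-2$, and equals $c_1+1/|s|$ for $s\ge-\frac12$, with $c_1$ a real constant.

Near $Y$ put $\bar r=(\varrho/\varepsilon-c_1)/A$, so that $d\bar r=\vartheta_1$. Sets such as $\{\bar r\le2\}$ and $\{\bar r\ge1\}$ are understood to include everything on the corresponding side of the collar. The transported structure is defined on $\{\bar r\le2\}$ and satisfies
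$$g_K=\frac{d\bar r^2}{\bar r^2}+\bar r^2\vartheta_2^2+g_H+O^*(\varepsilon)\qquad\text{for }2/A\le\bar r\le2.\tag{11}$$
Since $(s+\Phi')'=e^{2w}$, we also have $\Omega_K-\Omega_0=O^*(\varepsilon)$. Integrating along the normal geodesics gives $\Omega_K=\Omega_0+d\beta$, where $\beta=O^*(\varepsilon)$ vanishes deep inside $W$.

### Step 3. Walls

We use constants $1\ll\ell\ll\mu_*\ll T$, to be fixed later and independent of $\varepsilon$.

Cover $\{\bar r\ge-1\}$ by boxes $\{|r|<T',\ |(\theta,y)|<\Lambda\}$ centred in that set, where $T'=C(n)T$. In the $i$-th chart choose $p_i\in[3T',4T']$ so that the *slabs*
$$\{|r-p_i|<T,\ |(\theta,y)|<5\Lambda\}$$
are pairwise disjoint. This can be done one slab at a time if $C(n)$ is large: each of boundedly many earlier slabs excludes an interval of length at most $5T$. All slabs lie in $\{\bar r>T\}$. Each contains a *wall*
$$D_i=\{|r-p_i|\le1,\ |(\theta,y)|\le2\Lambda\}.$$

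Let $\nu:M\to[0,3]$ be supported in the slabs and given there by a fixed bump function of $((r-p_i)/T,\theta/\Lambda,y/\Lambda)$. Require $\nu=3$ on $\{|r-p_i|\le T/2,\ |(\theta,y)|\le4\Lambda\}$.

Let $\mu$ be a nondecreasing function of $\nu$, equal to 1 for $\nu\le2$ and to $\mu_*$ for $\nu=3$. Choose a smooth path $G_\tau$ of periodic compatible metrics from the Euclidean metric to $G_1$. Let $\tau$ be a function of $\nu$, equal to 0 for $\nu\le\frac12$ and to 1 for $\nu\ge1$. In each slab put
$$G=g_H+\big((G_\tau)_{ab}(y/\ell)-\delta_{ab}\big)dy_ady_b,$$
and put $G=g_H$ elsewhere.

Next we construct a warping function. Let $k>0$ be a smooth function with $k(r)=e^{-|r|}$ for $|r|\ge1$. Let $k_i$ be $k(r-p_i)$ multiplied by a fixed cutoff in $(r-p_i)/\Lambda$ that equals 1 near zero.

Normalizing standard bump functions gives $\chi_i\ge0$, supported in the doubled boxes, with $\sum\chi_i=\chi(\bar r)$. Here $\chi$ rises from 0 to 1 on $[-1,1]$, and $\chi-\frac12$ is odd. In the $i$-th chart define
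$$c_i(\theta,y)=\frac{\int\chi_i\,dr}{\int\mu k_i\,dr},\qquad f_i=\int_{-\infty}^r(\mu c_ik_i-\chi_i)\,dr.$$
By the choice of $c_i$, the function $f_i$ has compact support in the chart. We thus obtain global functions
$$V=\sum_i c_ik_i,\qquad f=\sum_i f_i.$$

On $\{\bar r\ge1\}$ they have the following properties.

**(a)** The functions $f,V,1/V$ and their derivatives are bounded independently of $\varepsilon$. The $\theta$- and $y$-derivatives of $f,V,\nu$ are $o(1)$.

**(b)** $1+\partial_rf=\mu V+o(1)$.

**(c)** $|\partial_r^jV|\le C_jV+o(1)$, with $C_j$ independent of $\ell,\mu_*,T$. Outside the walls, $\partial_r^2V=V+o(1)$.

**(d)** $\bar r+f=V+o(1)$ for $1\le\bar r\le T$.

For (a), the sums converge exponentially, and each derivative in $(\theta,y)$ gains a factor $1/\Lambda$, up to $O^*(\varepsilon)$. At each point some $\chi_i$ is bounded below, which bounds $c_i$ and hence $V$ below. Properties (b) and (c) follow from the definitions.

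For (d), in that range we have $\mu=1$ and $\int_{-\infty}^rk_i=k_i+o(1)$, since all the walls lie further out. We also have $\sum_i\int_{-\infty}^r\chi_i=\bar r+o(1)$.

### Step 4. A global almost Kähler structure

Fix $r_1\in(0,\frac12)$, independent of $\varepsilon$, with $V>4r_1$ on $\{\bar r\ge1\}$. Choose a function $x_0(\bar r)<2r_1$ on $(0,2]$ with positive derivative and $x_0=\bar r$ for $\bar r\le r_1$. Let $\zeta(\bar r)$ increase from 0 to 1 on $[1,2]$, and put
$$x=(1-\zeta)x_0+\zeta(\bar r+f)\qquad\text{for }0<\bar r\le T.$$
By (b) and (d), $\partial_rx$ is bounded below by a positive constant. Redefine $f=x-\bar r$ for $0<\bar r\le2$, and extend it by zero further inside.

Let $\zeta_0$ equal 1 for $\bar r\le r_1/2$ and 0 for $\bar r\ge r_1$. Put
$$\Omega=\Omega_0+d(\zeta_0\beta+f\vartheta_2)=\Omega_0+(\partial_rf)\,\vartheta_1\wedge\vartheta_2+o(1).$$
Since $1+\partial_rf$ is bounded below by a positive constant, the segment from $\Omega_0$ to $\Omega$ consists of cohomologous symplectic forms. By Moser's theorem, $\Omega$ is diffeomorphic to $\varepsilon^{-2}\omega$. It therefore suffices to find an $\Omega$-compatible metric with $\mathrm{Ric}<0$.

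Consider the three metrics
$$\begin{array}{ll}
g_K&\text{on }\{\bar r\le r_1\},\\[2pt]
dx^2/x^2+x^2\vartheta_2^2+g_H&\text{on }\{r_1/2\le\bar r\le T\},\\[2pt]
\mu^2\vartheta_1^2+V^2\vartheta_2^2+G&\text{on }\{\bar r\ge2\}.
\end{array}$$
By (11), (b) and (d), they agree up to $o(1)$ on overlaps and are $\Omega$-compatible up to $o(1)$. Patch them together and apply polar decomposition. This gives an $\Omega$-compatible structure $(g,J)$ that equals $g_K$ for $\bar r\le r_1/2$ and is $o(1)$-close to the listed metrics elsewhere.

On $\{\bar r>2/A\}$, put $H=\ker\vartheta_1\cap J\ker\vartheta_1$ and $\Sigma=H^\perp$. By (10) and (11),
$$\mathrm{Ric}(g)\le-\tfrac12g_\Sigma-c\varepsilon g,\qquad\delta=O(\varepsilon^{3/4})\qquad\text{for }2/A<\bar r\le r_1/2.\tag{12}$$

### Step 5. Negativity away from the walls

We apply Lemma 3 with the scale $\mu$ and with $B=8N$. The weight is $\alpha=\min\{1,(2x/r_1)^B\}$, extended by 1 outside the collar. There are two kinds of patches, both depending on a large constant $L\ll T$.

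*Collar patches.* Cover $Y$ by $g_0$-balls of radius $L\varepsilon$ with $L\varepsilon$-separated centres. Take the products of the tripled balls with $\{2/A<\bar r<8L\}$. Each ball has coordinates $(\theta,y)$ in which $\vartheta_2=d\theta$ and $g_H=|dy|^2$ up to $O^*(\varepsilon)$. With $z=\theta+i/x$, hypotheses 1 and 2 hold, and the error $\delta_0$ tends to zero with $\varepsilon$.

For cutoffs take products of a cutoff on the ball, a function of $\log(A\bar r)/L$, and a function of $\bar r/L$. The coordinate $\theta$ ranges over a length comparable to $LA$, and $x\ge2/A$. Hence the cutoffs have gradients $O(1/L)$ and bounded higher derivatives in the product metric. We arrange that the sets $\{\chi_U=1\}$ cover $\{e^{3L}/A\le\bar r\le4L\}$.

*Ordinary patches.* Cover $\{\bar r\ge4L,\ \mu\le\ell\}$ by boxes $\{|r|<L,\ |(\theta,y)|<L'\}$ centred in that set, and triple them. On a patch, $\mu$ and $\tau$ are constant up to $O(1/T)+o(1)$, with derivatives. For large $T$ we have $\mu\le2\ell<\mu_*$ there, so the patch misses $\{\nu=3\}$.

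On the patch, therefore, $V=C_+e^r+C_-e^{-r}+o(1)$, with $C_\pm\ge0$ not both zero. Let $\mu_U$ be the value of $\mu$ at the centre. The metric
$$dr^2+(C_+e^r+C_-e^{-r})^2\,d(\theta/\mu_U)^2$$
on $\mathbb R^2$ is complete with curvature $-1$, so it is isometric to $\mathbb H$. After rescaling $y$ by $\mu_U$, the other factor has matrix $G_\tau(\mu_Uy/\ell)$, up to a rigid motion. This is uniformly bounded with its derivatives, since $\mu_U\le\ell$.

Thus hypothesis 1 holds with $\delta_0=O(1/T)+o(1)$, and $\alpha=1$. If $L'$ is large in terms of $T$, standard box cutoffs have gradients $O(1/L)$ and uniformly bounded higher derivatives.

The constants $N_0,C_0,B$ depend only on $n$ and the path $G_\tau$. We may therefore fix $L$ so that the gradients are at most $\eta$. Let $g'$ be the metric given by Lemma 3. For $\bar r\le2/A$ it equals $g_K$. We check the other regions in turn.

1. **$2/A<\bar r\le e^{3L}/A$.** Here $\alpha=O(A^{-B})=O(\varepsilon^2)$. So (7) and (12) give $\mathrm{Ric}(g')<0$.

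2. **$e^{3L}/A\le\bar r\le r_1/2$.** Here $\delta^2=O(\varepsilon^{3/2})$. So (8) and (12) give $\mathrm{Ric}(g')<0$.

3. **$\bar r\ge r_1/2$ and $\mu\le\ell$.** Either $\mu=1$, or $\tau=1$ and the second factor has negative Ricci curvature. Hence $\mu^2\mathrm{Ric}(g)\le-g_\Sigma+C(\ell^{-2}+\delta_0)g$. Since $\alpha=1$, estimate (8) gives $\mathrm{Ric}(g')<0$ provided $\ell^{-2}+\delta_0\ll t^2$.

4. **$\mu\ge\ell$.** Freeze the slow dependence on $(\theta,y)$ near a given point. Up to $o(1)$, the metric $g$ is the product of
$$\gamma=\mu(r)^2dr^2+V(r)^2d\theta^2$$
with $G_1(y/\ell)$. The second factor has Ricci curvature at most $-c\ell^{-2}$. The first has curvature $K=-(V'/\mu)'/(\mu V)$. By (c), for large $T$,
$$K\le-\tfrac12\mu^{-2}\ \text{ outside the walls},\qquad |K|\le C\mu_*^{-2}\ \text{ on the walls}.\tag{13}$$
By (7), $\mathrm{Ric}(g')<0$ outside the walls if $t$ is small. The required bound on $t$ does not depend on $\ell,\mu_*,T$.

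### Step 6. Repairing the walls

Near $D_i$ we have $g'=g$ and $\mu=\mu_*$. Let $\zeta_i$ be a product of cutoffs in $r-p_i$ and in $(\theta,y)/\Lambda$. Take it equal to 1 on $D_i$ and supported in $\{|r-p_i|<2,\ |(\theta,y)|<3\Lambda\}$. Let $\phi\in C_c^\infty(-1,1)$ equal 1 on $[-\frac12,\frac12]$. Define
$$v=\kappa\,\zeta_i\cdot\Big(e^{i\mu_*r/\ell},\ \sum_{j\text{ even}}\phi(\log V-j)e^{ie^j\theta/\ell},\ \sum_{j\text{ odd}}\phi(\log V-j)e^{ie^j\theta/\ell}\Big).$$
In each sum at most one term is nonzero at a point, and for that term $e^j/V\in[e^{-1},e]$.

Freeze the slow variables as before, and measure in the metric $\ell^{-2}\gamma$. By (c),
$$|v|+|dv|+|\Delta v|\le C\kappa,\qquad\text{and}\qquad |dv(\cdot)|^2\ge c\kappa^2\ell^{-2}\gamma\ \text{ on }D_i.$$
These constants are independent of $\ell,\mu_*,T$.

Apply Lemma 2 to $G_1$, with its $\eta$ small compared with the negativity of $\mathrm{Ric}(G_1)$. Fix $\kappa$ small, depending only on $G_1$. Replace $G_1(y/\ell)$ by $G_1^v(y/\ell)$ near each wall, and apply polar decomposition again. Up to $o(1)$, the result is locally $\ell^2$ times the metric of Lemma 2. Its Ricci tensor is therefore at most
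$$K\gamma-c\,|dv(\cdot)|^2-c\ell^{-2}G+o(1).$$
Outside $D_i$ this is negative by (13). On $D_i$ it is negative once $C\mu_*^{-2}<c\kappa^2\ell^{-2}$.

All requirements are met by choosing the constants in the order
$$L,\quad t,\quad \kappa,\quad \ell,\quad \mu_*,\quad T,\quad r_1,\quad L',\quad \varepsilon .$$
We obtain an $\Omega$-compatible metric with negative Ricci curvature on all of $M$. Pulling it back by the Moser diffeomorphism and multiplying by $\varepsilon^2$ proves Proposition 4. ∎
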